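# The Tracy–Widom to Gaussian Transition for the Longest Common Subsequence of Two Random Words

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the longest common subsequence of two independent random words of length $n$, over an alphabet whose effective size $k$ grows with $n$ and whose letters have comparable probabilities. We determine its limit law for $n^{1/2-c_0}\le k=o(n^2)$, where $c_0>0$ is an absolute constant. For non-uniform letters a transition occurs at $k\asymp\sqrt n$. The limit is Tracy–Widom above this scale, Gaussian below it, and a convolution of the two laws at criticality. For uniform letters the Tracy–Widom law persists below $\sqrt n$. We compare the words with a determinantal model whose edge is randomly displaced. At and below the critical scale, the comparison error can be as large as the fluctuations. An entropy argument shows that this error is a deterministic shift.

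## 1. Introduction

The longest common subsequence is a standard measure of similarity between two strings. For independent words $X_1\cdots X_n$ and $Y_1\cdots Y_n$ with i.i.d. letters, its length is
$$
LC_n=\max\{l:\ X_{i_1}=Y_{j_1},\dots,X_{i_l}=Y_{j_l}\ \text{ for some } i_1<\dots<i_l,\ j_1<\dots<j_l\}.
$$
This is a last passage time in the matrix $(\mathbf 1\{X_i=Y_j\})$. The entries of that matrix are dependent, and a basic question is when this dependence changes the fluctuation law.

For a fixed alphabet, Chvátal and Sankoff [6] proved that $\mathbb E\,LC_n/n$ converges, and Steele [21] proved that the variance is at most $n$. Lember and Matzinger [14] obtained a linear lower bound for strongly biased binary letters. Houdré and Işlak [10] proved a central limit theorem under a linear lower bound on the variance.

Large alphabets suggest a different law. Kiwi, Loebl and Matoušek [13] showed that the Chvátal–Sankoff constant for $k$ uniform letters is $(2+o(1))/\sqrt k$. They used a comparison with increasing subsequences of random permutations, whose fluctuations are Tracy–Widom [1]. The Bernoulli matching model, in which the entries are made independent, is exactly solvable [15, 19, 20]. Majumdar and Nechaev [15] argued that its Tracy–Widom law carries over to $LC_n$ as $k\to\infty$. Matzinger and Torres [17] suggested that the fluctuations resemble those of the independent model for short words and change for long ones. These works do not locate the change or describe the law at which it happens.

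Our starting point is the conditional method of Wang and Yang [22] for Johansson's randomly deformed GUE [12]. They freeze the random diagonal and prove a trace-norm Airy approximation that is uniform in it. They then convolve the conditional estimate with the Gaussian displacement of the edge. Gravner, Tracy and Widom [8] found a related separation of conditional and averaged fluctuations in a growth model.

For words, the role of the diagonal is played by the probabilities of the letters that occur. Let $p$ be the letter law and $1/k=\sum_ap(a)^2$. Replace the matches by conditionally independent variables with means $k\,p(X_i)p(Y_j)$. Given the words, this model is determinantal, with Tracy–Widom fluctuations of order $n^{1/3}k^{-1/6}$. For non-uniform letters, its edge has Gaussian fluctuations of order $\sqrt{n/k}$. The two orders agree when $k\asymp\sqrt n$.

Our main result, Theorem 2.3, establishes this transition for $LC_n$ itself. We know of no earlier limit law for $LC_n$ with $k$ of order $\sqrt n$, or with $k$ a smaller positive power of $n$.

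The difficulty is that three matches at the corners of a rectangle force the fourth. Such configurations contribute a term of order $nk^{-3/2}$, which reaches the size of the fluctuations exactly when $k\asymp\sqrt n$. A bound on this term is therefore not enough. We write it as a sum of local statistics along nearly optimal paths, and prove that these statistics decouple from the length. The proof adapts the entropy method of Guo, Papanicolaou and Varadhan [9]. The total entropy dissipated in a strip is much smaller than its height, and this forces local equilibrium even at the exceptional location of the optimal path. The environment seen from a geodesic in exponential last passage percolation was studied, by other methods, by Martin, Sly and Zhang [16].

Section 2 states the results. Section 3 treats the determinantal model. Sections 4 and 5 study nearly optimal paths and derive the comparison formula. Sections 6 and 7 prove the decoupling. Section 8 completes the proof, and Section 9 discusses what remains open. A Poincaré inequality is proved in Appendix A.

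## 2. Main results

All limits are taken as $n\to\infty$. Constants $c,C>0$ may vary between occurrences. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-A})$ for every $A$. The complement is then called *negligible*. We write $Z\prec z$, or $Z=O_\prec(z)$, if $|Z|\le n^\varepsilon z$ w.o.p. for every $\varepsilon>0$. Such bounds are uniform in all indices. They pass to expectations for the polynomially bounded variables used here.

### 2.1. Assumptions and centering

The letters of both words are i.i.d. with a law $p$ on a finite alphabet. The law may depend on $n$. Define
$$
k=\Big(\sum_ap(a)^2\Big)^{-1},\qquad h=\sqrt k,\qquad \Lambda=\frac nh .
$$

**Assumption 2.1.** There is a constant $C_0$ such that $C_0^{-1}\le k\,p(a)\le C_0$ for every letter $a$.

**Assumption 2.2.** With $c_0=10^{-7}$, we have $n^{1/2-c_0}\le k=o(n^2)$.

The *weights* $a_i=k\,p(X_i)$ and $b_j=k\,p(Y_j)$ are i.i.d. with mean one. Their variance $\sigma_n^2$ vanishes exactly when $p$ is uniform. Set
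$$
R_n^0=2n\,\mathbb E\frac{a_1}{a_1+h},\qquad \theta_n=\sqrt2\,\sigma_n\Big(\frac{\sqrt n}{k}\Big)^{1/3}.
$$

### 2.2. Phase diagram and main theorem

Let $\chi$ have the GUE Tracy–Widom law $F_2$, and let $G$ be an independent standard Gaussian variable.

**Theorem 2.3.** *Suppose Assumptions 2.1 and 2.2 hold. There are deterministic numbers $R_n=R_n^0+O_\prec(nk^{-3/2})$ with the following properties.*

1. *If $\theta_n\to0$, then $(LC_n-R_n)/\Lambda^{1/3}\Rightarrow\chi$.*
2. *If $\theta_n\to\theta\in(0,\infty)$, then $(LC_n-R_n)/\Lambda^{1/3}\Rightarrow\chi+\theta G$.*
3. *If $\theta_n\to\infty$, then $(LC_n-R_n)/(\sigma_n\sqrt{2n/k})\Rightarrow G$.*

**Corollary 2.4.** *Under the same assumptions, the limit for uniform letters is always $\chi$. If instead $\sigma_n\to\sigma>0$, the limit is as follows.*

| Alphabet size | Limit |
|---|---|
| $k/\sqrt n\to0$ | $G$ |
| $k/\sqrt n\to\gamma\in(0,\infty)$ | $\chi+\sqrt2\,\sigma\gamma^{-1/3}G$ |
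| $k/\sqrt n\to\infty$ | $\chi$ |

**Remark 2.5.** The substance of the theorem is the range at and below $\sqrt n$. We have not optimized $c_0$. Any positive value covers the critical window and part of the Gaussian phase.

## 3. Conditional Airy approximation and the edge displacement

For a $0$–$1$ matrix, let $L$ be the largest number of ones in a sequence of positions that increases strictly in both indices.

**Proposition 3.1.** *Let $(u_i)$ and $(v_j)$ be finite families of positive numbers, depending on $n$, whose maxima tend to zero. Suppose that $U=\sum u_i$ and $V=\sum v_j$ tend to infinity, with $U\asymp V$. Then*
$$
e(\zeta)=\sum_i\frac{u_i}{u_i+e^{-\zeta}}+\sum_j\frac{v_j}{v_j+e^{\zeta}}
$$
*has a local minimum at a point $\zeta_*=\frac12\log(V/U)+o(1)$. For a matrix of independent Bernoulli$(u_iv_j)$ entries,*
$$
(L-e(\zeta_*))/(UV)^{1/6}\Rightarrow\chi .
$$

*Proof.* Locally uniformly in $\mathbb C$, we have $e(\zeta)=Ue^\zeta+Ve^{-\zeta}+o(U)$. This gives $\zeta_*$. Replacing $(u_i,v_j)$ by $(u_ie^{\zeta_*},v_je^{-\zeta_*})$ preserves the law of the matrix. We may thus assume that $\zeta_*=0$ and $U,V\sim N:=\sqrt{UV}$.

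*The determinant.* Realize the ones as the nonzero entries of a matrix of independent geometric variables with ratios $u_iv_j$. After reversing the columns, the RSK correspondence identifies $L$ with the number of rows of a partition $\lambda$ whose law is proportional to $s_\lambda(u)s_\lambda(v)$. Gessel's identity [7] and the Borodin–Okounkov formula [4] give
$$
\mathbb P(L\le l)=\det(I-\mathsf K)_{\ell^2\{l,l+1,\dots\}},\qquad
\mathsf K(s,t)=\sum_{r\ge1}[\psi]_{s+r}\,[1/\psi]_{-t-r}.
$$
Here $\psi(z)=\prod_i(1+u_iz)/\prod_j(1+v_j/z)$, and brackets denote Laurent coefficients on the unit circle.

*The Airy factors.* Put $\Psi(\zeta)=\log\psi(e^\zeta)-\log\psi(1)-e(0)\zeta$. This function and its first two derivatives vanish at zero, and $\Psi'''=e''$. Hence, on compact sets,
$$
\Psi(\zeta)=2N(\sinh\zeta-\zeta)+o(N)|\zeta|^3 .
$$
The same expansion holds for $-\Psi(-\zeta)$. For an integer $s=e(0)+N^{1/3}x$,
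$$
\frac{[\psi]_s}{\psi(1)}=\frac1{2\pi\mathrm i}\int \exp\{\Psi(\zeta)-N^{1/3}x\zeta\}\,d\zeta,
\qquad \zeta=N^{-1/3}+|t|+\mathrm it,\quad |t|\le\pi .
$$
The quantity $\psi(1)[1/\psi]_{-s}$ is the same integral with $-\Psi(-\zeta)$ in place of $\Psi(\zeta)$.

We have $\sinh|t|\cos t-|t|\le-c|t|^3$ on $[-\pi,\pi]$. So both phases have real part at most $C-cN|t|^3$ on the contour. Substitute $\zeta=N^{-1/3}z$ and apply dominated convergence. Both integrals, multiplied by $N^{1/3}$, converge locally uniformly to $\operatorname{Ai}(x)$. They are bounded by $C_{x_0}e^{-x}$ for $x\ge-x_0$.

The two factors of $\mathsf K$, viewed as rescaled step kernels, therefore converge in Hilbert–Schmidt norm. Their product converges in trace norm to the Airy kernel, and the determinant converges to $F_2$. ∎

Let $L^0$ be the value of $L$ for the $n\times n$ matrix whose entries, given the words, are independent Bernoulli$(a_ib_j/k)$ variables.

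**Proposition 3.2.** *The three limits of Theorem 2.3 hold for $L^0-R_n^0$.*

*Proof.* Take $u_i=a_i/h$ and $v_j=b_j/h$. Proposition 3.1 applies to every sequence of pairs of words, so its conclusion is uniform in the words. Thus $(L^0-e(\zeta_*))/(UV)^{1/6}$ is asymptotically Tracy–Widom and asymptotically independent of the words. Also $U/\Lambda\to1$ and $V/\Lambda\to1$ in probability.

The variable $e'(0)$ has mean zero and variance $O(n/k)$, while $e''\asymp\Lambda$ on bounded intervals. Hence $e(\zeta_*)-e(0)\to0$ in probability.

Finally, $e(0)$ is a sum of $2n$ bounded i.i.d. variables. Its mean is $R_n^0$, and its variance is
$$
(1+o(1))\,2\sigma_n^2n/k=(1+o(1))\,\theta_n^2\Lambda^{2/3}.
$$
It is asymptotically Gaussian whenever this variance diverges. The three limits follow. ∎

## 4. Geometry of nearly optimal paths

### 4.1. The interpolating matrices

Let $U_{ij}$ be independent uniform variables on $[0,1]$. For $0\le s\le n$, let $\mathbb P_s$ describe the matrix
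$$
M_{ij}=\begin{cases}\mathbf 1\{X_i=Y_j\},& i\le s,\\ \mathbf 1\{U_{ij}\le a_ib_j/k\},& i>s.\end{cases}
$$
Then $L=L^0$ under $\mathbb P_0$, and $L=LC_n$ under $\mathbb P_n$.

Given all variables not attached to row $i$, the entry $M_{ij}$ has mean $b_j/k$. Given all variables not attached to column $j$, it has mean $a_i/k$. Regard a set of positions as a set of edges between rows and columns, and call it *occupied* if all its entries are ones. Removing leaves one at a time gives
$$
\mathbb P_s(\text{a given forest with } e\text{ edges is occupied})\le(C_0/k)^e. \tag{4.1}
$$

Draw position $(i,j)$ as the grid cell with upper right corner $(i,j)$, where $i$ is the height. A *path* moves right, up, or diagonally across a cell. Its weight is the sum of the entries it crosses diagonally. Let $L(z,z')$ be the maximal weight from $z$ to $z'$. We write $L(R)$ for the same quantity when $R$ is the rectangle with these corners.

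A path across $R$ is *$r$-optimal* if its weight is at least $L(R)-r$. The grid points it visits and the cells it crosses are *$r$-good*. A path crosses at most one cell in each row and column. Consequently, altering boundedly many rows and columns changes the parameter $r$ by a bounded amount.

**From now on, lengths are measured in units of $h$ grid steps**, with rounding understood. A rectangle or piece of path with width $x$ and height $y$ has *length* $x+y$ and *direction* $(x-y)/(x+y)$. A rectangle is *balanced* if $1/2\le x/y\le2$.

In *stretched coordinates*, row $i$ has height $a_i/h$ and column $j$ has width $b_j/h$. By Hoeffding's inequality, stretching changes the length $t$ of an interval by $O_\prec(\sqrt{t/h})$. In these coordinates the rows above $s$ can be coupled with a unit Poisson process, with expected discrepancy $O(k^{-2})$ per cell.

Changing one of the variables $X_i,Y_j,U_{ij}$ changes $L(R)$ by at most one. The event $L(R)\ge l$ is certified by $3l$ of these variables. Talagrand's inequality [11, Theorem 2.29] therefore gives, for a median $\mathsf m$ of $L(R)$,
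$$
\mathbb P_s(|L(R)-\mathsf m|\ge t)\le4\exp\{-t^2/(12(\mathsf m+t))\}. \tag{4.2}
$$

### 4.2. Shape and straightness

Put $D=\lceil\log n\rceil^{12}$. The next lemma is a quantitative form of the block argument in [13].

**Lemma 4.1.** *W.o.p., every rectangle satisfies $|L(R)-2\sqrt{xy}|\le CD^{-1/3}(x+y+D)$.*

*Proof.* First let $x+y\le3D$. Given the other rows, row $i$ raises $L(R)$ by $\mathbf 1\{Z\ge1\}$, where $Z$ counts its ones in a certain set of columns. The conditional mean of $Z$ is the same for both kinds of row, and $|\mathbf 1\{Z\ge1\}-Z|\le\binom Z2$. By (4.1), $\mathbb E_sL(R)-\mathbb E_0L(R)=O(D^3/h)$.

Under $\mathbb P_0$, use the Poisson coupling. The expected number of points sharing a row or column with another point is $O(D^3/h)$. For a Poisson rectangle of area $A$, the longest increasing chain has mean $2\sqrt A+O(1+A^{1/6})$, by [1]. Thus $\mathbb E_sL(R)=2\sqrt{xy}+O(D^{1/3})$. By (4.2), w.o.p. all these small rectangles have error $O(D^{2/3})$.

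For a larger rectangle, cutting the diagonal into pieces of length about $D$ gives the lower bound. Cutting an optimal path in the same way, and applying the Cauchy–Schwarz inequality, gives the upper bound. ∎

Curvature now gives straightness, as in Newman's argument [18].

**Lemma 4.2.** *Fix $r$, and work on the event of Lemma 4.1. In a balanced rectangle of direction $u_0$, every piece of length $t$ of an $r$-optimal path has direction $u_0+O(1/\log n+D/t)$. If $t\ge CD$, the piece crosses a one, and its sides have ratio between $1/3$ and $3$.*

*Proof.* Bisect the path repeatedly by length, until the pieces have length between $D$ and $2D$. Consider a piece of length $t$ and direction $u$, whose halves have directions $u'$ and $u''$. Their rectangles satisfy $L(R)\le L(R')+L(R'')+r$. Since $2\sqrt{xy}=t\sqrt{1-u^2}$,
$$
\sqrt{1-u^2}-\tfrac12\big(\sqrt{1-u'^2}+\sqrt{1-u''^2}\big)\le CD^{-1/3}. \tag{4.3}
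$$
Up to rounding, $u=(u'+u'')/2$. The second derivative of $\sqrt{1-u^2}$ is at most $-1$, so $|u'-u|\le CD^{-1/6}$.

Summing over $O(\log n)$ generations shows that each final piece has direction $u_0+O(1/\log n)$. By Lemma 4.1, its weight is at least $D/2$. Any piece of the path is a union of final pieces and two ends of length $O(D)$. ∎

### 4.3. The good set is thin

Divide a horizontal or vertical grid line into intervals of unit length. Let $\mathcal N_r$ count the intervals that contain an $r$-good point. We bound it by a local modification argument, a method familiar from [3].

**Proposition 4.3.** *For fixed $r$, we have $\mathcal N_r\prec1$ on every grid line of every balanced rectangle.*

*Proof.* We treat horizontal lines. The argument for vertical lines is the same. We may assume that the rectangle has length at least $D^4$.

*A good event.* Let $\mathcal G$ be the event of Lemma 4.1 together with these two properties.

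- There is no increasing sequence of $D$ ones in which every step has both sides at most $CD$ and one side at most $D^{-2}$.
- Every square of side $D^4$ contains at most $2D^{10}$ ones.

The expected number of sequences of the first kind is at most $n^2(C/D)^{D-1}$. By (4.1) and a first moment bound, w.o.p. no square of side $D^4$ has $D$ ones in one row or column, or $D^9$ ones in distinct rows and columns. This implies the second property. So $\mathcal G$ holds w.o.p.

Put $A=n^\varepsilon$ and fix a large integer $m$. Consider strictly increasing sequences $\pi$ of $m$ cells that have diameter at most $D^3$ and lie within $D^3$ of the given line. Let $M^\pi$ be $M$ with the rows of $\pi$ set to zero. Call $\pi$ *admissible* if, in $M^\pi$, some $r$-optimal path crosses every cell of $\pi$ and $\mathcal N_{r+m}\ge A$. Let $Z$ count the sequences that are admissible and occupied in $M$.

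*A lower bound for $\mathbb E_sZ$.* Suppose that $\mathcal G$ holds and $\mathcal N_r\ge A$. Choose $cA/D^3$ good points on the line at mutual distances at least $5D^3$. Each lies on an $r$-optimal path. By Lemma 4.2, that path has $D$ consecutive ones within distance $CD^2$ of the point. Two successive ones among these span a rectangle with both sides larger than $D^{-2}$.

Every increasing $\pi$ strictly inside that rectangle is admissible. Indeed, the path can be rerouted through $\pi$ without losing a one, and none of its original ones lies in a row of $\pi$. There are at least $c(kD^{-4})^m$ such sequences for each chosen point.

Given all variables outside its rows, $\pi$ is occupied with probability at least $(C_0k)^{-m}$. Therefore
$$
\mathbb E_sZ\ge AD^{-Cm}\,\mathbb P_s(\mathcal N_r\ge A,\ \mathcal G).
$$

*An upper bound for $\mathbb E_sZ$.* Fix an optimal path of $M$ and a point $z$ where it meets the line. If $\pi$ is admissible and occupied, then $\mathcal N_{r+2m}\ge A$ in $M$, and $L(M)\ge L(M^\pi)+m-r$. The fixed path thus crosses ones in at least $m-r$ rows of $\pi$. On $\mathcal G$, these ones lie within $5D^3$ of $z$.

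On $\mathcal G$, at most $(2D^{10})^m$ occupied sequences come within $10D^3$ of $z$. For any other admissible occupied $\pi$, there are $m-r$ of its rows that each contain a second one. These second ones lie in distinct new columns, within a window of width $10D^3$. By (4.1), the expected number of such configurations is at most
$$
Cn^2(D^3h)^{3m-r}k^{-(2m-r)}\le n^2D^{Cm}h^{-(m-r)}.
$$

Given $A'$, we can therefore choose $m$ so that
$$
\mathbb P_s(\mathcal N_r\ge n^\varepsilon)\le n^{-\varepsilon/2}\,\mathbb P_s(\mathcal N_{r+2m}\ge n^\varepsilon)+O(n^{-A'}).
$$
Iterating $\lceil2A'/\varepsilon\rceil$ times, with a new $m$ each time, proves the claim. ∎

For a set $S$ of cells, let $M^S$ be $M$ with all rows and columns meeting $S$ set to zero. It is independent of the entries in $S$.

**Corollary 4.4.** *Fix $r$, and a connected bipartite graph with $v$ vertices and a marked subforest with $e$ edges. Consider its copies that contain a given row, consist of $r$-good cells, and have the marked forest occupied. Their expected number is $O_\prec(h^{v-1}k^{-e})$. For $e=0$, the number itself is $O_\prec(h^{v-1})$.*

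*Proof.* Every row and column has $O_\prec(h)$ good cells. Building a copy along a spanning tree proves the case $e=0$. If $S$ is $r$-good in $M$, it is $(r+v)$-good in $M^S$. The latter event is independent of the entries in $S$, and it implies that $S$ is $(r+2v)$-good in $M$. Now apply (4.1) and the case $e=0$. ∎

## 5. Row replacement

We pass from $\mathbb P_0$ to $\mathbb P_n$ by Lindeberg's method. For a function $\Phi$ of nonnegative integer matrices, write
$$
\nabla_S\Phi(M)=\sum_{T\subset S}(-1)^{|S\setminus T|}\,\Phi(M+\mathbf 1_T).
$$
Call $\Phi$ *$r$-determined* if it depends only on the $r$-optimal paths and their weights.

Let $\mathcal S_i$ consist of the following sets, where $j\ne j'$:

- the *corners* $\{(i,j),(i,j'),(i',j)\}$ with $i'\ne i$, carrying the coefficient $c_S=\mathbb Ea_1^3-(\mathbb Ea_1^2)^2$;
- the *rectangles* $\{i,i'\}\times\{j,j'\}$ with $i'<i$, carrying the coefficient $c_S=\mathbb Ea_1^3$.

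**Proposition 5.1.** *On a balanced rectangle, let $\Phi$ be $r$-determined, with $|\Phi(M)-\Phi(M')|\le C(1+|L(M)-L(M')|)$. Then*
$$
\mathbb E_i\Phi-\mathbb E_{i-1}\Phi=k^{-3}\,\mathbb E_{i-1}\sum_{S\in\mathcal S_i}c_S\nabla_S\Phi+O_\prec(k^{-2}).
$$
*In particular, the left side is $O_\prec(k^{-3/2})$.*

*Proof.* Every matrix below differs from $M$ in boundedly many rows and columns. Its $r$-optimal paths are therefore $r'$-optimal for $M$, with $r'$ fixed. In this proof, good means $r'$-good for $M$. Entries that are not good have no effect on $\Phi$, and $\nabla_S\Phi$ vanishes unless $S$ is good.

Suppose that we set boundedly many rows or columns to zero, obtaining $M'$, and that this removes $Z$ good ones. Möbius inversion expresses $\Phi(M)$ as the sum of $\nabla_T\Phi(M')$ over all subsets $T$ of these ones. Keeping only $|T|\le l$ causes an error $O\big(\binom Z{l+1}\big)$, since the error is zero for $Z\le l$ and $O(Z^l)$ otherwise.

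By Corollary 4.4, an error bounded by the number of occupied, good, connected sets through row $i$ with five or six vertices has expectation $O_\prec(k^{-2})$. Call such an error *small*.

Expand in the ones of row $i$, with $l=3$. The remainder is small. We examine the terms $S$ by size.

*Sizes zero and one.* These terms have the same expectation under $\mathbb P_i$ and $\mathbb P_{i-1}$, because $M_{ij}$ has conditional mean $b_j/k$ in both cases.

*Size three.* Replacing $M'$ by $M^S$ has an effect only if a column of $S$ contains another good one. This error is small. The expectation then factors as $k^{-3}\mathbb Ea_1^3\cdot\mathbb E\nabla_S\Phi(M^S)$, under either law.

*Size two.* Expand $\nabla_S\Phi(M')$ in the subsets $T$ of the remaining ones in the two columns of $S$, with $l=2$. The remainder is small, and so are the terms in which $T$ meets two rows. In the other terms, we may replace the base matrix by $M^{S\cup T}$, with a small error. Their expectations become
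$$
\mathbb P(S\cup T\text{ is occupied})\cdot\mathbb E\nabla_{S\cup T}\Phi(M^{S\cup T}).
$$
The second factor is the same under both laws. The first factor is as follows.

- For $T=\emptyset$, it is $k^{-2}\mathbb Ea_1^2$ under both laws.
- For a corner, it is $k^{-3}\mathbb Ea_1^3$ under $\mathbb P_i$, and $k^{-3}(\mathbb Ea_1^2)^2$ under $\mathbb P_{i-1}$.
- For a rectangle, it is $k^{-3}\mathbb Ea_1^3$ if both rows are defined by equality of letters, and $O(k^{-4})$ otherwise.

The $O(k^{-4})$ terms contribute $O_\prec(h^3k^{-4})$ in total.

It remains to replace $M^{S\cup T}$ by $M$ in the second factor. This has an effect only if one of the restored rows or columns contains a good one. By Corollary 4.4, the total error is $O_\prec(k^{-3}h^4k^{-1})=O_\prec(k^{-2})$. The last assertion follows because $O_\prec(h^3)$ sets in $\mathcal S_i$ are good. ∎

The statistic that governs the comparison is
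$$
V_i=h^{-3}\sum_{S\in\mathcal S_i}c_S\nabla_SL .
$$
It is $4$-determined, and $V_i\prec1$. Before studying it, we sharpen the shape estimate.

**Lemma 5.2.** *Every balanced rectangle of length $t=x+y\le k^2$ satisfies*
$$
L(R)=2\sqrt{xy}-\frac{\mathbb Ea_1^2}{h}\,t+O_\prec(1+\sqrt t).
$$

*Proof.* By Lemma 4.1 we may assume $t\ge D$. Under $\mathbb P_0$, the function in Proposition 3.1 is
$$
e(\zeta)=ye^\zeta+xe^{-\zeta}-\frac{\mathbb Ea_1^2}{h}\big(ye^{2\zeta}+xe^{-2\zeta}\big)+O(t/k)+O_{\mathbb P}(\sqrt t),
$$
uniformly on bounded intervals. Its minimum is $2\sqrt{xy}-t\,\mathbb Ea_1^2/h+O_{\mathbb P}(\sqrt t)$. Proposition 3.1, applied along arbitrary sequences of rectangles, places the median of $L(R)$ within $O(\sqrt t)$ of the stated value.

Proposition 5.1 gives $|\mathbb E_sL(R)-\mathbb E_0L(R)|\prec th\,k^{-3/2}\le\sqrt t$. Now use (4.2) under both laws. ∎

## 6. Entropy and local equilibrium

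In this section and the next, we assume $k^{1.45}\le\Lambda\le k^{1.52}$ and set
$$
\ell=k^{0.99},\quad w=k^{1.15},\quad \delta=k^{-0.24},\quad \Delta=k^{0.001},\quad W=\Delta^{0.01}.
$$
Fix $s$ with $k^{1.4}\le s/h\le\Lambda-k^{1.4}$, and work under $\mathbb P_s$. Let $\mathcal R$ be the rectangle with heights in $[s/h+\ell,\,s/h+2\ell]$ and horizontal coordinates within $w$ of $s/h$. Define
$$
f(z)=L((0,0),z),\qquad g(z)=L(z,(n,n)).
$$
A point $z$ is $r$-good exactly when $f(z)+g(z)\ge L-r$.

By Lemmas 4.2 and 5.2, a $4$-good point at these heights, at distance $d$ from the diagonal, satisfies $d^2/\Lambda\prec\sqrt\Lambda$. Since $\Lambda^{3/4}\le k^{1.14}$,
$$
\text{w.o.p. every $4$-optimal path traverses $\mathcal R$ within its middle half.} \tag{6.1}
$$

### 6.1. Comparison with stationary profiles

Condition on the words. The cells above row $s$ are then independent. The increments of $f$ along grid edges belong to $\{0,1\}$. A cell with entry $M_{ij}$ maps its (bottom, left) increments to its (top, right) increments by
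$$
(0,0)\mapsto(M_{ij},M_{ij}),\quad(1,1)\mapsto(0,0),\quad(1,0)\mapsto(1,0),\quad(0,1)\mapsto(0,1). \tag{6.2}
$$
Let $\pi_\rho$ be the product law with odds $\rho b_j/h$ on horizontal edges in column $j$, and odds $a_i/(\rho h)$ on vertical edges in row $i$. The product of these odds is the probability of $M_{ij}=1$. Hence (6.2) is reversible for $\pi_\rho$. This is the stationary model of [2, 20], with row and column parameters.

Extend $\mathcal R$ down to height $s/h$, and by $w$ on each side. Let $f^\pm$ follow (6.2) in this larger rectangle, using the same cells as $f$ and independent boundary increments of law $\pi_{1\pm\delta}$. Along every down-right path, the increments of $f^\pm$ have law $\pi_{1\pm\delta}$. We use the path-crossing comparison of [5].

**Lemma 6.1.** *W.o.p., $f-f^-$ and $f^+-f$ are nondecreasing along all down-right paths in $\mathcal R$.*

*Proof.* Let $z\in\mathcal R$ lie at height $y$ above $s/h$, and take an optimal path from the origin to $z$. Its overall direction is $O(k^{-1/4})$. Repeat the bisection in Lemma 4.2, now using Lemma 5.2. The linear term cancels in (4.3), and the right side becomes $O_\prec(t^{-1/2})$. A piece of length $t$ in the bisection therefore has direction $O_\prec(t^{-1/4}+k^{-1/4})$.

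The part of the path above height $s/h$ consists of at most two pieces from each generation and an end of length $O(D)$. Its width is thus $y+O_\prec(\ell^{3/4})$.

Next, $f^\pm(z)$ is the maximum of $f^\pm(z_0)+L(z_0,z)$ over the points $z_0$ on the bottom and left sides of the larger rectangle. Put $\rho=1\pm\delta$. If $z_0$ is on the bottom, at horizontal distance $d$ from $z$, its value is
$$
\text{const}-\rho d+L(z_0,z)+O_\prec(1+\sqrt d+d/h).
$$
By Lemma 4.1, points on the left side lose at least $w/3$, and a maximizer has $d/y=1+o(1)$. For such $d$, Lemma 5.2 reduces the value to $\text{const}-\rho d+2\sqrt{dy}+O_\prec(\sqrt\ell)$. Hence $d=y/\rho^2+O_\prec(\ell^{3/4})$.

Now $\delta\ell$ exceeds $\ell^{3/4}$ by a power of $n$. So the optimal paths for $f^-$ start to the left of those for $f$, and those for $f^+$ start to the right.

Let $z'$ be the right or lower neighbor of $z$. The path for $f^-(z')$ must meet the path for $f(z)$ at a grid point. Exchanging their final parts gives $f(z')+f^-(z)\ge f(z)+f^-(z')$. The argument for $f^+$ is the same. ∎

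After a half-turn of the picture, all statements about $f$ hold for $g$.

### 6.2. The entropy bound

A *cut* is a down-right path from the upper left to the lower right corner of $\mathcal R$. The *state* of $f$ on a cut consists of its increments and its value at the upper left corner. The reference law for the state is $\pi_{1-\delta}$ times the uniform law on $\{0,\dots,n\}$.

Let $\mathcal H$ be the relative entropy, given the words, of the state on the cut formed by the left and bottom sides of $\mathcal R$.

**Lemma 6.2.** $\mathbb E\mathcal H\prec k^{0.91}$.

*Proof.* Let $\omega$ and $\omega^-$ be the increments of $f$ and $f^-$ on this cut, and let $Z$ be their Hamming distance. By Lemma 6.1, w.o.p. $Z$ is at most the total increase of $f^+-f^-$ along the cut. This increase is $O_\prec(\delta w+\sqrt w)=O_\prec(k^{0.91})$.

Given the words, the Shannon entropies satisfy
$$
\operatorname{Ent}(\omega^-)-\operatorname{Ent}(\omega)\le C\log n\,(1+\mathbb E[Z\mid X,Y]),
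$$
since $\omega^-$ is recovered from $\omega$ by listing the discrepancies. Also, $|\log\pi_{1-\delta}(\omega)-\log\pi_{1-\delta}(\omega^-)|\le CZ\log n$. As $\omega^-$ has law $\pi_{1-\delta}$, these two inequalities bound the relative entropy of $\omega$. The corner value adds at most $\log(n+1)$. ∎

### 6.3. Replacement by equilibrium in one box

Tile $\mathcal R$ by square boxes of side $\Delta$, allowing incomplete boxes at the boundary. We use three tilings, shifted horizontally by $\Delta/3$, so that the middle thirds of the boxes partition each horizontal line away from its ends.

For each tiling, move the cut across the boxes one layer at a time, from left to right. Within a box, move it across one row at a time. Given the words, the states of $f$ form a Markov chain that preserves the reference laws. Let $d_{B,i}\ge0$ be the decrease of relative entropy at row $i$ of box $B$. Let $d'_{B,i}$ be the analogous quantity for $g$, with the cuts taken in reverse order. Lemma 6.2 gives
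$$
\mathbb E\sum_{B,i}(d_{B,i}+d'_{B,i})\prec k^{0.91}. \tag{6.3}
$$

Call a horizontal grid line $t$ *inner* if its distance from the horizontal sides of the boxes is at least $50W$. All but a fraction $O(W/\Delta)$ of the lines in $\mathcal R$ are inner. Write $\operatorname{Av}_t$ for the average over inner lines.

For a complete box $B$ meeting an inner line $t$, let $I$ be their intersection, and let $\Gamma$ be the cut just after row $t$ of $B$ is crossed. The *slab* is the part of $B$ between $I$ and the line $40W$ below it.

Let $Q=Q_{B,t}$ be the joint law, given the words, of $f$ and $g$ on $\Gamma$ and of $f$ and $M$ in the slab. Under $Q$, the values of $g$ are independent of the remaining data, since they use disjoint cells.

Call an edge of $I$ a *particle* of $f$ or $g$ if that function changes along it. Let $\mathcal C$ consist of the words and the values of $f$ and $g$ on $\Gamma$ outside the interior of $I$. It determines the particle numbers $N_+$ of $f$ and $N_-$ of $g$.

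Define a second law $\bar Q$ in three steps.

1. Keep the law of $\mathcal C$.
2. Sample the two particle sets independently from $\mu_{N_+}$ and $\mu_{N_-}$, where $\mu_N(A)\propto\prod_{j\in A}b_j$ on sets of $N$ edges.
3. Fill the slab using the stationary conditional law given $f$ on $\Gamma$.

Write $A'\sim A$ if $A'$ is obtained from $A$ by moving one particle without passing another. The following inequality is proved in Appendix A.

**Lemma 6.3.** *For $N\le2\Delta$ and every real function $\phi$,*
$$
\operatorname{Var}_{\mu_N}\phi\le\frac{C\Delta^3}{h}\sum_A\mu_N(A)\sum_{A'\sim A}(\phi(A')-\phi(A))^2 .
$$

**Proposition 6.4.** *The Hellinger distances $\eta_{B,t}=\|\sqrt Q-\sqrt{\bar Q}\|_2$ satisfy*
$$
\operatorname{Av}_t\sum_B\mathbb E\,\eta_{B,t}^2\prec k^{-0.07}.
$$

*Proof.* Consider any consecutive steps of the chain. Let $\phi_0^2$ and $\phi_1^2$ be the densities of the initial state $\omega_0$ and final state $\omega_1$ with respect to their reference laws. Let $\mathbf P$ be the stationary joint law of the states and cells. The entropy decrease $d$ equals the relative entropy of $\phi_0^2\mathbf P$ with respect to $\phi_1^2\mathbf P$. Hence
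$$
\mathbf E(\phi_0(\omega_0)-\phi_1(\omega_1))^2\le d. \tag{6.4}
$$
Applied to the slab, this bounds the squared Hellinger cost of step 3 by the sum of $d_{B,i}$ over its rows.

For step 2, apply (6.4) to row $t$ alone. By reversibility, the conditional law of $\omega_0$ given $\omega_1$ is generated by (6.2) after a half-turn, with fresh cell entries. Let $\iota(\omega)$ be the result, starting from $\omega$, when these entries all vanish. They do so with probability at least $1/2$.

Suppose that $\omega'$ is obtained from $\omega$ by moving a particle rightward to column $j$, without passing another. Starting from $\omega$, a single fresh one in column $j$ produces $\iota(\omega')$. To check this, consider the increment entering cell $j$ from the right. If it is zero, the one moves the nearest particle on its left to $j$. If it is one, that particle is removed in both configurations.

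These events have probability at least $c/k$, and they are disjoint for distinct $j$. Now use
$$
(\phi_1(\omega)-\phi_1(\omega'))^2\le2\big(\phi_1(\omega)-\phi_0(\iota(\omega'))\big)^2+2\big(\phi_0(\iota(\omega'))-\phi_1(\omega')\big)^2 .
$$
Each $\omega'$ arises from at most $\Delta h\le k$ states $\omega$, and the two have comparable reference probabilities. Summing, and noting that left moves are the inverses of right moves, gives
$$
\mathbf E\sum_{\omega'\sim\omega_1}(\phi_1(\omega')-\phi_1(\omega_1))^2\le Ck\,d_{B,t}.
$$

Replacing $\phi_1^2$ by a conditional mean has squared Hellinger cost at most twice the mean conditional variance of $\phi_1$. By Lemma 6.3, this cost is at most $C\Delta^3h\,d_{B,t}$ on $\{N_+\le2\Delta\}$. The complement is negligible by Lemma 6.1. The same bound holds for $g$, with $d'_{B,t+1}$.

Sum over $B$ and average over the roughly $\ell h$ inner lines. By (6.3), the total is $O_\prec((W+\Delta^3)k^{0.91}/\ell)=O_\prec(k^{-0.077})$. ∎

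## 7. The environment seen from the maximum

Let $H_B$ be the maximum of $f+g$ on $I$, and let $x$ be its leftmost maximizer. Let $H_o$ be the maximum on the rest of $\Gamma$, including the endpoints of $I$. Set
$$
O_B=\{H_B\ge H_o\},\qquad E_B=O_B\cap\{x\text{ is in the middle third of }I\}.
$$
By (6.1), w.o.p. $\max(H_B,H_o)=L$. Proposition 4.3 then gives $\sum_B\mathbf 1_{O_B}\prec1$.

If $|\Psi_B|\le\mathbf 1_{O_B}$, the Cauchy–Schwarz inequality yields
$$
|Q\Psi_B-\bar Q\Psi_B|\le2\eta_{B,t}\sqrt{Q(O_B)}+\eta_{B,t}^2 .
$$
A second application of that inequality, with Proposition 6.4, gives
$$
\operatorname{Av}_t\sum_B\mathbb E|Q\Psi_B-\bar Q\Psi_B|\prec k^{-0.03},
\qquad \operatorname{Av}_t\sum_B\mathbb E\,\bar Q(O_B)\prec1. \tag{7.1}
$$
We may therefore compute under $\bar Q$, provided errors are small relative to $\bar Q(O_B)$.

### 7.1. A bridge near its maximum

On $I$, the function $f+g$ steps up at particles of $f$ and down at particles of $g$. Let $\tau$ count its steps up to $x$, and put $K=\lfloor W^2\rfloor$. In stretched coordinates, place each particle uniformly within its column.

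**Lemma 7.1.** *There is an event $E_B'\subset E_B$ such that*
$$
\bar Q(E_B\setminus E_B')\le C\Delta^{-1/6}\bar Q(O_B),
$$
*up to a term with negligible expectation. It consists of the two particle sets being disjoint and a condition on $(\mathcal C,H_B,\tau,x)$ that implies $H_B>H_o+4$. Given $E_B'$ and these data, the following hold under $\bar Q$.*

*(a) With probability $1-O(W^{-1/2})$, every point of $I$ where $f+g\ge H_B-4$ is within $W$ of $x$.*

*(b) The signs and stretched spacings of the $K$ nearest steps on each side of the step at $x$ are within total variation $O(\Delta^{-1/4})$ of a law depending only on $K$.*

*Proof.* The law of $\mathcal C$ is the same under $Q$ and $\bar Q$. By Lemma 6.1, we may assume that $|N_\pm-\Delta|\le\Delta^{0.6}$, and that $f$ changes by at most $100W$ along the right side of the slab. We may also assume that stretching changes distances in $B$ by at most $k^{-1/5}$.

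*The height of the maximum.* Given the singly and doubly occupied edges, the signs of the steps are uniformly ordered. Consider a level at heights $\alpha,\beta\ge0$ above the left and right endpoints. If no edge is doubly occupied, the reflection principle gives the probability of reaching this level as
$$
\binom{N_++N_-}{N_++\beta}\Big/\binom{N_++N_-}{N_+}
=\prod_{l=1}^{\beta}\Big(1-\frac{\alpha}{N_++l}\Big)_+ . \tag{7.2}
$$
Each double occupation lowers $N_+$ and $N_-$ by one, which can only lower this product. So conditioning on $O_B$ does not increase the probability of a double occupation, which is $O(\Delta/h)$.

By (7.2), heights above $\Delta^{2/3}$ are negligible. For heights up to $2\Delta^{2/3}$, raising the level by one multiplies (7.2) by
$$
\frac{N_+-\alpha}{N_++\beta+1}=1-O(\Delta^{-1/3}).
$$
We may thus require $H_B\ge H_o+\Delta^{1/6}$, at relative cost $O(\Delta^{-1/6})$.

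*The positions.* When the particle sets are disjoint, the positions of the steps are independent of their signs. They are i.i.d. with weights $b_j$, conditioned to be distinct. W.o.p., the number on either side of a step in the middle third is therefore twice the length of that side, up to a factor $1+O(\Delta^{-1/3})$. Define $E_B'$ by all the restrictions made so far.

Given $\tau$ and $x$, the stretched positions on each side are i.i.d. uniform, up to total variation $O(\Delta/h)$. For $N'$ uniform points in an interval of length $l$, the first $K$ spacings have density
$$
\frac{N'!}{(N'-K)!}\,l^{-K}(1-\Sigma/l)^{N'-K},
$$
where $\Sigma$ is their sum. On $\Sigma\le K$, this equals $2^Ke^{-2\Sigma}(1+O(K\Delta^{-1/3}))$. So the spacings are close to independent exponential variables of rate two.

*The signs.* Given $H_B$ and $\tau$, the two sides are independent. On the right, the depth $H_B-f-g$ is a uniform nonnegative walk from $0$ to some $\beta\in[\Delta^{1/6},\Delta^{2/3}]$. By reflection, the number of continuations from depth $d\le K$, with $N''\asymp\Delta$ steps remaining, is
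$$
\binom{N''}{(N''+\beta-d)/2}\,\frac{2(d+1)(\beta+1)}{N''}\,\big(1+O(K\Delta^{-1/3})\big). \tag{7.3}
$$
The binomial coefficient varies with $d$ by a factor $1+O(K\Delta^{-1/3})$. Up to this relative error, a nonnegative initial segment of $K$ steps that ends at depth $d$ has probability $(d+1)2^{-K}$. These numbers sum to one, by optional stopping. The left side is the same after removing its first step. This proves (b).

For (a), stop after $\lfloor W\rfloor$ steps, at depth $d$. Apply (7.3) also to $(d-5,\beta-5)$. The probability of a later visit to depth at most four is bounded by
$$
\frac5{d+1}+\frac5{\beta+1}+O(K\Delta^{-1/3}).
$$
Under the law just found, the mean of $1/(d+1)$ is the probability that a simple random walk stays nonnegative for $\lfloor W\rfloor$ steps. This is $O(W^{-1/2})$. Finally, these steps span a length at most $W$, except with probability $O(\Delta^{-1/4})$. ∎

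Call a horizontal line *localized* if all its $4$-good points lie within $W$ of its leftmost $0$-good point.

**Corollary 7.2.** $\operatorname{Av}_t\mathbb P_s(t\text{ is not localized})\prec W^{-1/2}$.

*Proof.* Take the box whose middle third contains the leftmost $0$-good point. Then $E_B$ holds. By (6.1), a $4$-optimal path that meets the line outside $I$ also meets $\Gamma$ outside the interior of $I$. This forces $H_o\ge H_B-4$. So if the line is not localized, either $E_B'$ fails or the event in Lemma 7.1(a) fails. Sum over $B$ using (7.1). ∎

### 7.2. Decoupling the local statistic

A hat denotes truncation to the interval $[-W^{1/4},W^{1/4}]$. Since $V_i\prec1$, we have $\widehat V_i=V_i$ w.o.p.

**Proposition 7.3.** *There is a deterministic number $\kappa_n\prec1$, independent of $s$, such that every $\varphi:\mathbb Z\to\mathbb C$ with $|\varphi|\le1$ satisfies*
$$
\frac1{\ell h}\sum_{1.2\ell h\le i-s\le1.8\ell h}
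\big|\mathbb E_s[\varphi(L)(\widehat V_i-\kappa_n)]\big|\prec W^{-1/4}.
$$

*Proof.* Let $t$ be the line at distance $20W$ above line $i$. We may discard the indices for which $i$ or $t$ is not inner.

*A local version of $V_i$.* On $E_B$, let the *window* be the part of the slab within horizontal distance $200W$ of $x$. Define
$$
L^{\rm loc}=\max_{z,z'}\{f(z)+L(z,z')+g(z')\},
$$
where $z$ is on the bottom of the window and $z'$ is on its top. Let $V_B=h^{-3}\sum c_S\nabla_SL^{\rm loc}$, where the sum is over the sets $S\in\mathcal S_i$ inside the window.

Suppose that line $i$ is localized. By Lemma 4.2, all $4$-optimal paths traverse the heights of the slab inside one vertical strip of width $124W$. Hence exactly one box satisfies $E_B$, and all these paths pass through its window. Therefore $\nabla_SL^{\rm loc}=\nabla_SL$ for $S$ inside the window.

Lemma 4.2 also shows that a $4$-good cell sharing a column with a $4$-good cell of row $i$ lies within $7W$ of that row. So every $S\in\mathcal S_i$ with $\nabla_SL\ne0$ is inside the window, and $V_B=V_i$.

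Corollary 7.2 now gives, for any $|\kappa|\le W^{1/4}$,
$$
\mathbb E_s[\varphi(L)(\widehat V_i-\kappa)]
=\sum_B\mathbb E\,Q\big[\mathbf 1_{E_B}\,\varphi(H_B)(\widehat V_B-\kappa)\big]+\mathrm{err}_i, \tag{7.4}
$$
where the average of $|\mathrm{err}_i|$ is $O_\prec(W^{-1/4})$. By (7.1) and Lemma 7.1, we may replace $Q$ by $\bar Q$ and $E_B$ by $E_B'$, within the same error.

*The slab under $\bar Q$.* By reversibility, the slab is generated from an independent matrix $M^*$ of Bernoulli$(a_ib_j/k)$ entries through
$$
f(z)=\min_{z'}\{f(z')-L^*(z,z')\}. \tag{7.5}
$$
Here $z'\ge z$ ranges over the top and right sides of the slab, and $L^*$ is the passage time in $M^*$.

W.o.p., every subinterval of $I$ of length $d\ge W$ contains at least $d/2$ particles of $f$. By Lemma 4.1, $L^*(z,z')=o(d)$ when the horizontal distance is $d\ge K/8$. On the right side, $f$ varies by at most $100W$. Thus, for $z$ in the window, we may restrict (7.5) to points of $I$ within $K/4$ of $x$. W.o.p., this interval is covered by the steps in Lemma 7.1(b).

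Given the increments, an entry of $M$ is determined by (6.2) whenever its input is $(0,0)$. The other entries retain their independent Bernoulli laws. Since $f$ varies by $O(\Delta)$ in the slab, there are $O(\Delta^2h)$ such entries. They all vanish except with probability $O(\Delta^2/h)$.

Up to these exceptional events, $V_B$ is therefore a function of the steps in Lemma 7.1(b) and the ones of $M^*$ within horizontal distance $K/4$ of $x$.

*Comparison of two conditionings.* Take any two values of $(s,t,B,\mathcal C,H_B,\tau,x)$ allowed by $E_B'$, and translate both maximizers to the origin. Use Lemma 7.1(b) for the steps and the Poisson coupling for $M^*$. With probability $1-O(\Delta^{-1/4})$, the two samples can be coupled so that:

- the signs of the steps agree;
- corresponding steps and corresponding ones are within $O(k^{-1/5})$ of each other;
- in each coordinate direction, these points, the sides of the windows and row $i$ are separated by at least $k^{-1/10}$.

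The last condition fails with probability $O(\Delta^2k^{-1/10})$ for the limiting spacings and the Poisson process.

On this event, the coordinates have the same relative order in the two samples. Inserting or deleting empty rows and columns does not affect (6.2). Hence $\nabla_SL^{\rm loc}$ agrees in the two samples, unless one of the indices $j,j',i'$ of $S$ is within $O(k^{-1/5})$ of one of the $O(\Delta)$ listed coordinates. The two values of $V_B$ therefore differ by $O(\Delta^2k^{-1/5})$.

It follows that all the conditional means of $\widehat V_B$ lie within $O(W^{1/4}\Delta^{-1/4})$ of one another. Let $\kappa_n$ be one of them. The factor $\varphi(H_B)$ is fixed by the conditioning, so (7.4) and (7.1) give the asserted estimate. Taking $\varphi=1$ shows that $\kappa_n\prec1$. ∎

## 8. Proof of the phase diagram

*Proof of Theorem 2.3.* Let $\lambda\ne0$ satisfy $|\lambda|\le C\Lambda^{-1/3}$, and put $\psi_i=\mathbb E_ie^{\mathrm i\lambda L}$. By Proposition 3.2 and Lévy's continuity theorem, it suffices to find $R_n$, independent of $\lambda$, such that
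$$
\psi_n-e^{\mathrm i\lambda(R_n-R_n^0)}\psi_0\longrightarrow0. \tag{8.1}
$$
Proposition 5.1 applies to $\Phi=e^{\mathrm i\lambda L}/\lambda$. If $\Lambda<k^{1.45}$, it gives
$$
|\psi_n-\psi_0|\prec|\lambda|nk^{-3/2}\le C\Lambda^{2/3}/k\le Ck^{-1/30},
$$
and we take $R_n=R_n^0$. Otherwise, Assumption 2.2 gives $k^{1.45}\le\Lambda\le k^{1.52}$, so Sections 6 and 7 apply.

*Transfer of the decoupling estimate.* The function $W^{-1/4}e^{\mathrm i\lambda L}(\widehat V_i-\kappa_n)$ is bounded and $4$-determined. By Proposition 5.1, its expectations under $\mathbb P_s$ and $\mathbb P_{i-1}$ differ by
$$
O_\prec(\ell h\,k^{-3/2})=O_\prec(k^{-0.01})\qquad\text{when }0<i-s\le2\ell h .
$$
Sum Proposition 7.3 over $s$. The rows excluded near the two ends form a fraction $O(k^{-0.05})$ of all rows. We obtain
$$
\sum_{i=1}^n\big|\mathbb E_{i-1}[e^{\mathrm i\lambda L}(V_i-\kappa_n)]\big|\prec nW^{-1/4}. \tag{8.2}
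$$

*Summing the replacements.* For $S\in\mathcal S_i$, Taylor's formula gives
$$
\nabla_Se^{\mathrm i\lambda L}=\mathrm i\lambda e^{\mathrm i\lambda L}\nabla_SL+O(\lambda^2),
$$
and both differences vanish unless $S$ is $4$-good. Proposition 5.1 and (8.2) therefore imply
$$
\psi_i=(1+\mathrm i\lambda k^{-3/2}\kappa_n)\,\psi_{i-1}+r_i,
\qquad
\sum_i|r_i|\prec|\lambda|nk^{-3/2}\big(W^{-1/4}+k^{-1/2}+|\lambda|\big).
$$
By Assumption 2.2,
$$
|\lambda|nk^{-3/2}\le Cn^{2/3}k^{-4/3}\le Cn^{4c_0/3},\qquad W^{1/4}\ge n^{10c_0}.
$$
Hence $\sum_i|r_i|\to0$. Also $n(\lambda k^{-3/2}\kappa_n)^2\to0$. Iterating the recursion proves (8.1), with
$$
R_n=R_n^0+\kappa_n\,nk^{-3/2}. \qquad ∎
$$

*Proof of Corollary 2.4.* For uniform letters, $\theta_n=0$. If $\sigma_n\to\sigma>0$, the three cases give $\theta_n\to\infty$, $\theta_n\to\sqrt2\,\sigma\gamma^{-1/3}$ and $\theta_n\to0$, respectively. ∎

## 9. Concluding remarks

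Three effects determine the law of $LC_n$ in the range considered. Optimization over alignments produces the Tracy–Widom variable. The random weights of the letters move the edge by a Gaussian amount. The remaining dependence among the matches affects only the centering.

The theorem does not cover $k<n^{1/2-c_0}$. The restriction comes from the small power gained in Proposition 7.3. For letters that stay non-uniform, we expect the Gaussian limit to continue through that range.

For uniform letters, the theorem rules out a transition at $\sqrt n$ but does not locate the true one. A heuristic count suggests where it lies. A word has about $n/\sqrt k$ pairs of equal letters within $\sqrt k$ positions of each other, and each pair should affect the conditional mean by order $k^{-1/2}$. The resulting variance $nk^{-3/2}$ equals $\Lambda^{2/3}$ at $k=n^{2/7}$. We leave this prediction open.

## Appendix A. Proof of Lemma 6.3

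The segment $I$ has $J\asymp\Delta h$ edges. Let $\nu$ be the law on these edges proportional to $b_j$, so that $\nu(j)\asymp1/J$. Then $\mu_N$ is the law of $N$ independent samples from $\nu$, conditioned to be distinct. Since $N^2/J\to0$, a sample from $\mu_N$ avoids any prescribed $2N$ edges with probability at least $1/2$.

Write the variance as half the mean squared difference between two independent samples, and compare each with a third sample disjoint from both. This gives
$$
\operatorname{Var}_{\mu_N}\phi\le C\,\mathbb E\big[(\phi(\{\xi_1,\dots,\xi_N\})-\phi(\{\xi_1',\dots,\xi_N'\}))^2;\ \text{all }2N\text{ edges distinct}\big],
$$
where the $\xi_l$ and $\xi_l'$ are independent with law $\nu$. Replace one coordinate at a time. By the Cauchy–Schwarz inequality, the right side is at most $CN^2$ times the mean squared effect of one replacement, on the event that the $N+1$ edges involved are distinct.

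Let $Z=\{z_0<\dots<z_N\}$ be those edges. The two configurations are each obtained by deleting one element of $Z$. Their squared difference is at most
$$
N\sum_{l=0}^{N-1}\big(\phi(Z\setminus\{z_l\})-\phi(Z\setminus\{z_{l+1}\})\big)^2 .
$$
Here $Z\setminus\{z_l\}\sim Z\setminus\{z_{l+1}\}$, and this pair determines $Z$. Moreover, $Z$ has probability at most $CNJ^{-1}\mu_N(Z\setminus\{z_l\})$. Summing over $Z$ proves the inequality with constant $CN^4/J\le C\Delta^3/h$. ∎

## References

1. J. Baik, P. Deift and K. Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, *J. Amer. Math. Soc.* 12 (1999).
2. A.-L. Basdevant, N. Enriquez, L. Gerin and J.-B. Gouéré, Discrete Hammersley's lines with sources and sinks, *ALEA* 13 (2016).
3. J. van den Berg and H. Kesten, Inequalities for the time constant in first-passage percolation, *Ann. Appl. Probab.* 3 (1993).
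4. A. Borodin and A. Okounkov, A Fredholm determinant formula for Toeplitz determinants, *Integral Equations Operator Theory* 37 (2000).
5. E. Cator and L. Pimentel, On the local fluctuations of last-passage percolation models, *Stochastic Process. Appl.* 125 (2015).
6. V. Chvátal and D. Sankoff, Longest common subsequences of two random sequences, *J. Appl. Probab.* 12 (1975).
7. I. Gessel, Symmetric functions and P-recursiveness, *J. Combin. Theory Ser. A* 53 (1990).
8. J. Gravner, C. Tracy and H. Widom, A growth model in a random environment, *Ann. Probab.* 30 (2002).
9. M. Guo, G. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Comm. Math. Phys.* 118 (1988).
10. C. Houdré and Ü. Işlak, A central limit theorem for the length of the longest common subsequences in random words, *Electron. J. Probab.* 28 (2023).
11. S. Janson, T. Łuczak and A. Ruciński, *Random Graphs*, Wiley, 2000.
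12. K. Johansson, From Gumbel to Tracy–Widom, *Probab. Theory Related Fields* 138 (2007).
13. M. Kiwi, M. Loebl and J. Matoušek, Expected length of the longest common subsequence for large alphabets, *Adv. Math.* 197 (2005).
14. J. Lember and H. Matzinger, Standard deviation of the longest common subsequence, *Ann. Probab.* 37 (2009).
15. S. Majumdar and S. Nechaev, Exact asymptotic results for a model of sequence alignment, arXiv:q-bio/0410012.
16. J. Martin, A. Sly and L. Zhang, Convergence of the environment seen from geodesics in exponential last-passage percolation, arXiv:2106.05242.
17. H. Matzinger and F. Torres, Fluctuations of the longest common subsequence for sequences of independent blocks, arXiv:1001.1273.
18. C. Newman, A surface view of first-passage percolation, *Proceedings of the International Congress of Mathematicians*, Zürich, 1994.
19. V. Priezzhev and G. Schütz, Exact solution of the Bernoulli matching model of sequence alignment, *J. Stat. Mech.* (2008).
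20. T. Seppäläinen, Increasing sequences of independent points on the planar lattice, *Ann. Appl. Probab.* 7 (1997).
21. J. M. Steele, An Efron–Stein inequality for nonsymmetric statistics, *Ann. Statist.* 14 (1986).
22. S. Wang and G. Yang, Moderate deviations for the largest eigenvalue of a randomly deformed Gaussian unitary ensemble, arXiv:2608.26745.
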